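\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coj}[thm]{Conjecture}
\newcommand{\K}{\mathbb K}
\newcommand{\BD}{\mathbb D}
\newcommand{\BA}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CH}{\mathcal H}
\newcommand{\CS}{\mathcal S}
\newcommand{\CU}{\mathcal U}
\newcommand{\CW}{\mathcal W}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\oO}{\mathrm O}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
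\newcommand{\diag}{\operatorname{diag}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bks}{\backslash}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Ginzburg-Rallis models]{Ginzburg-Rallis models and the exterior cube root number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sharpen the uniqueness of Ginzburg-Rallis models to a bound given by the exterior cube root number. The bound holds for every irreducible representation and is attained by the generic ones. This proves the local Ginzburg-Rallis conjecture, with its epsilon dichotomy, over all local fields of characteristic zero.
\end{abstract}
\maketitle

\section{Introduction and main results}

Ginzburg and Rallis \cite{GR} conjectured that the central value of the exterior cube L-function of a cuspidal representation of $\GL_6$ is detected by a period on $\GL_3$ over a suitable quaternion algebra. As for the triple product L-function, local root numbers should determine that algebra. This local statement is our subject.

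Let $\K$ be a local field of characteristic zero, $\psi$ a nontrivial unitary character of $\K$, and $\chi$ a character of $\K^\times$. For a quaternion algebra $\BD$ over $\K$, put $\eps(\BD)=1$ if $\BD$ is split and $\eps(\BD)=-1$ otherwise. Let $S$ be the subgroup of $G_\BD=\GL_3(\BD)$ formed by the elements
\[
s=\begin{bmatrix}1&b&d\\0&1&c\\0&0&1\end{bmatrix}
\begin{bmatrix}a&0&0\\0&a&0\\0&0&a\end{bmatrix},
\qquad\text{and put}\quad \chi_S(s)=\chi(\det a)\,\psi(\tr(b+c)),
\]
with the reduced norm and trace. Representations are smooth and admissible. For archimedean $\K$ they are Fr\'echet of moderate growth, and functionals are continuous. Put
\[
m(\pi)=\dim\Hom_S(\pi,\chi_S).
\]
We only consider $\pi$ with central character $\chi^2$, since otherwise $m(\pi)=0$. The uniqueness theorem says that
\begin{equation}\label{uniq}
m(\pi)\le 1\quad\text{for irreducible }\pi .
\end{equation}
It is due to Jiang, Sun and Zhu \cite{JSZ} for archimedean $\K$. For the other fields see Nien \cite{Ni} and Jiang, Li and Xi \cite{JLX}.

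Let $\phi$ be a six dimensional Langlands parameter with determinant $\chi^2$. Then $\Lambda^3\phi\otimes\chi^{-1}$ is symplectic, and
\[
\eps(\phi,\chi):=\eps(\tfrac12,\Lambda^3\phi\otimes\chi^{-1},\psi)
\]
is a sign independent of $\psi$. Call $\phi$ \emph{even} if all its indecomposable summands have even dimension, and \emph{odd} otherwise. Let $I_\BD(\phi)$ be the standard module of $G_\BD$ with parameter $\phi$, and write $I(\phi)$ when $\BD$ is split. If $\BD$ is not split, then $I_\BD(\phi)$ is zero for odd $\phi$ by convention. The generic representations of $\GL_6(\K)$ are the irreducible $I(\phi)$, and their Jacquet-Langlands transfers are the corresponding $I_\BD(\phi)$.

\begin{coj}[\cite{GR,Ji}; see \cite{W1}]\label{conj}
If $I(\phi)$ is irreducible, then exactly one quaternion algebra $\BD$ has $m(I_\BD(\phi))\ne0$, namely the one with $\eps(\BD)=\eps(\phi,\chi)$.
\end{coj}

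The closest earlier work is that of Wan. For tempered $\phi$ he proved that exactly one $\BD$ occurs \cite{W1,W2}. For tempered $\phi$ and $\chi=1$ he also identified $\BD$, except when $\K$ is nonarchimedean and $I(\phi)$ is a discrete series or is induced from a discrete series of $\GL_4\times\GL_2$. Further special cases are in \cite{BW}, and a general framework is in \cite{WZ}. For nontempered $\phi$ and archimedean $\K$, the paper \cite{W2} proves the conjecture under restrictions on the exponents, and gives an inequality for even $\phi$. Wang \cite{Wg} compares certain $p$-adic induced representations with trilinear models. As far as we know, the conjecture was open for general supercuspidal representations and for general nontempered ones.

\begin{thm}\label{A}
Let $\K$ be any local field of characteristic zero.
\begin{enumerate}
\item[(a)] Every irreducible representation $\pi$ of $G_\BD$ with parameter $\phi$ satisfies
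\[
m(\pi)\le\frac{1+\eps(\BD)\,\eps(\phi,\chi)}2 .
\]
\item[(b)] If $I(\phi)$ is irreducible, or if $\phi$ is even, then
\[
m(I_\BD(\phi))=\frac{1+\eps(\BD)\,\eps(\phi,\chi)}2 .
\]
\end{enumerate}
In particular, Conjecture \ref{conj} holds.
\end{thm}

For a nongeneric $\pi$ whose bound in (a) is $1$, we do not decide whether the bound is attained. We will reduce Theorem \ref{A} to the tempered case, where the new statement is the following.

\begin{thm}\label{B}
Let $\K$ be nonarchimedean, and let $\pi=I(\phi)$ be tempered. Then $m(\pi)=1$ if and only if $\eps(\phi,\chi)=1$.
\end{thm}

The proof uses the zeta integral of \cite{GR}, which pairs $\pi$ with a degenerate principal series of $\GSp_6$. At the centre of symmetry this series splits as $R_+\oplus R_-$, with one summand for each quaternion algebra. There are three steps.

\smallskip\noindent(a) If $m(\pi)=1$, the integral vanishes on $R_-$. This is an orbit analysis on the space of symplectic forms. One orbit does carry a functional, and we show that it cannot be extended.

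\smallskip\noindent(b) If $m(\pi)=0$, the integral vanishes on $R_+$. This is proved by unfolding unitary representations.

\smallskip\noindent(c) Two global functional equations show that the root number tells which summand carries the integral.

\smallskip
The role of $R_\pm$ is modelled on the work of Harris and Kudla \cite{HK}, and the Siegel-Weil formula already motivated the conjecture in \cite{GR}. Unitary unfolding comes from \cite[\S9.5]{SV}. The reduction to tempered parameters by positivity of exponents is in the spirit of \cite{MW}, and the analytic continuation follows \cite{GSS}. One input is a recent preprint: the stability theorem of Deng and She \cite{DS}. It enters only in Proposition \ref{gamma}, which identifies the Langlands-Shahidi factors with the Artin factors.

Section \ref{gen} collects notation and known facts. Section \ref{std} treats standard modules; it contains all the new work needed for archimedean $\K$. Steps (a) and (b) occupy Sections \ref{minus} and \ref{plus}, and Section \ref{glob} prepares step (c). The theorems are proved in Sections \ref{pfB} and \ref{pfA}, and Section \ref{cons} gives two consequences.

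\section{Generalities}\label{gen}

\subsection{Parameters}
Replacing $(\pi,\chi)$ by $(\pi\otimes\mu,\chi\mu^3)$ changes neither $m$ nor $\eps$, so we assume that $\chi$ is unitary. Write $\phi=\bigoplus\phi_j$ with $\phi_j$ indecomposable. A \emph{deformation} of $\phi$ is a parameter $\bigoplus\phi_j|\cdot|^{z_j}$ with $\sum z_j\dim\phi_j=0$. Every $\phi$ has a tempered deformation.

\begin{lem}\label{sign}
The sign $\eps(\phi,\chi)$ is invariant under deformation. It equals $1$ if $\phi$ is odd.
\end{lem}
\begin{proof}
The sign is continuous in the $z_j$. If $\phi$ is odd, write $\phi=\phi'\oplus\phi''$ with $\dim\phi'=1$ or $3$. Then $\Lambda^3\phi\otimes\chi^{-1}=\tau\oplus\tau^\vee$, where $\tau\otimes\chi$ is $\phi'\otimes\Lambda^2\phi''$ or $\det\phi'\oplus(\Lambda^2\phi'\otimes\phi'')$ respectively. In both cases $\det\tau$ is a square, so $\eps(\phi,\chi)=\det\tau(-1)=1$.
\end{proof}

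\begin{thm}[Wan \cite{W1}]\label{wan}
Let $\K\neq\C$, let $D$ be the quaternion division algebra, and let $\phi$ be tempered. Then $m(I(\phi))+m(I_D(\phi))=1$. If $\K=\R$, then $m(I(\phi))=1$ if and only if $\eps(\phi,\chi)=1$.
\end{thm}
The last assertion is stated there for $\chi=1$. This suffices, since every character of $\R^\times$ is a cube.

\subsection{Groups}
Write $S=S_0U$, with $S_0\cong\BD^\times$ and $U$ unipotent, and put $\xi=\chi_S|_U$. The group $G_\BD$ acts on $V=E_1\oplus E_2\oplus E_3$, where each $E_i$ is a copy of the simple $\BD$-module $E$. The group $S$ preserves $V_1=E_1$ and $V_2=E_1\oplus E_2$.

For split $\BD$ we write $G=\GL_6(\K)$, with centre $Z$ and upper unipotent subgroup $N$. Let $e_1,\dots,e_6$ be the standard basis, $E_{ij}$ the matrix units, and $x_{ij}(t)=1+tE_{ij}$. Let $H=\GSp(J_0)$, with similitude character $\lambda$, where $J_0$ is the antidiagonal form with $J_0(e_i,e_{7-i})=(-1)^{i+1}$. Then $S_0\subset H$, and $\lambda=\det$ on $S_0=\GL_2(\K)$. The inverse of the $J_0$-adjoint is an automorphism of $G$ which preserves $S$ and inverts $\chi_S$. Hence
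\begin{equation}\label{dual}
\Hom_S(\pi,\chi_S)\cong\Hom_S(\pi^\vee,\chi_S^{-1})\qquad(\pi\text{ irreducible}).
\end{equation}

\subsection{The degenerate principal series}
Let $P_H\subset H$ be the stabilizer of the Lagrangian $\CL=\la e_1,e_2,e_4\ra$. Let $\CI(s)$ be the normalized induction to $H$ of the character $|\det(p|_\CL)|^s|\lambda(p)|^{-3s/2}$ of $P_H$. For $\K=\C$ the representation $\CI(0)$ is irreducible \cite{LZ}. For nonarchimedean $\K$ we have
\[
\CI(0)=R_+\oplus R_- .
\]
Here $R_{\eps(\BD)}$ is the space of $\oO(\BD)$-coinvariants of the Weil representation of $\Sp_6\times\oO(\BD)$. The two summands are irreducible and inequivalent under $\Sp_6$ \cite{KR}, and both are $H$-stable.

We realize $R_-$ as $\CS(D^3)^{\oO(D)}$, in the Schr\"odinger model for $\la e_1,e_2,e_3\ra$. The unipotent radical of the stabilizer of this Lagrangian acts through the Gram matrix of $x=(x_1,x_2,x_3)$. A Levi element with matrix $A$ on the Lagrangian and similitude $\lambda$ acts by
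\[
\varphi(x)\mapsto|\det A|^2|\lambda|^{-3}\varphi(\gamma^{-1}xA),
\]
where $\gamma$ is any similitude of $D$ with factor $\lambda$. Since the norm form of $D$ is anisotropic, we have the following.
\begin{enumerate}
\item[(R1)] The coinvariants of $R_-$ under the long root group of a line $\ell$ form the representation $\CS(D^2)^{\oO(D)}$ of $\Sp(\ell^\perp/\ell)$. The unipotent radical of the stabilizer of $\ell$ acts trivially on them.
\item[(R2)] For an isotropic plane $X$, the coinvariants under $\Sym^2X$ form the Steinberg representation $\St=\CS(D)^{\oO(D)}$ of $\GL(X^\perp/X)$, twisted by $|\det_X|^2|\lambda|^{-2}$. The unipotent radical of the stabilizer of $X$ acts trivially on them.
\end{enumerate}

\subsection{Unfolding}\label{mackey}
Let $\theta$ be a unitary character of a closed subgroup $C\subset G$. Let $A$ be a unipotent subgroup normalized by $C$, with $[A,A]\subset\ker\theta$. Let $\widehat A$ be the affine space of unitary characters of $A$ which extend $\theta|_{A\cap C}$. By Fourier transform on $(A\cap C)\bks A$, the unitary induction $\Ind_C^G\theta$ is the direct integral of the $\Ind_{C_\eta A}^G(\theta\eta)$ over the $C$-orbits of $\eta\in\widehat A$. If one orbit has full measure, the isomorphism is
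\[
F\mapsto\int_{(A\cap C)\bks A}F(a\,\cdot)\,\eta(a)^{-1}da .
\]
We call this \emph{unfolding along $A$}.

\section{Standard modules}\label{std}

\begin{prp}\label{deform}
{\rm(a)} For even $\phi$, the number $m(I_\BD(\phi))$ is invariant under deformation.

{\rm(b)} If $\phi$ is odd and $I(\phi)$ is irreducible, then $m(I(\phi))\ge1$.
\end{prp}

Let $\phi$ be even. Then $I_\BD(\phi)$ is induced from an essentially square integrable representation $\sigma=\bigotimes\sigma_j$, with exponents $s_1\ge s_2\ge\cdots$. It is a space of sections over a variety of flags $W_1\subset W_2\subset\cdots$ in $V$, with $\sigma_j$ attached to $W_j/W_{j-1}$. The group $S$ has finitely many orbits there. The open orbit contains the flag made of sums $E_i\oplus\dots\oplus E_3$. Its stabilizer in $S$ is $S\cap L$, where $L$ is the block diagonal Levi subgroup.

\begin{lem}\label{open}
Restriction to the open orbit gives an injection
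\[
\Hom_S(I_\BD(\phi),\chi_S)\hookrightarrow\Hom_{S\cap L}(\sigma,\chi_S),
\]
which is bijective if $\K$ is nonarchimedean.
\end{lem}
\begin{proof}
Let $x$ be a flag with stabilizer $Q_x=L_xN_x$, and put $S_x=S\cap Q_x$. The conormal space to its orbit is $\mathfrak c=\mathfrak n_x\cap\mathfrak s^\perp$. By Bruhat theory (see \cite{CS} for archimedean $\K$), an element of the kernel gives a nonzero element of
\begin{equation}\label{bruhat}
\Hom_{S_x}\bigl(\sigma\,\delta_{Q_x}^{1/2}\delta_{S_x}^{-1}\otimes\Sym^d\mathfrak c_\C,\ \chi_S\bigr)
\end{equation}
for some nonopen orbit and some $d\ge0$. In the nonarchimedean case $d=0$ and the last factor is omitted.

After conjugating by $U$, we have $W_j=\bigoplus_iF_{ij}$ with $F_{ij}\subset E_i=E$. If $\xi$ is nontrivial on $U\cap N_x$, then \eqref{bruhat} vanishes. This happens unless $F_{1j}\subset F_{2j}\subset F_{3j}$ for all $j$. For nonsplit $\BD$ only the open orbit remains. For split $\BD$, put $A=\la e_3,e_5\ra$ and $B=\la e_1,e_3,e_5,e_6\ra$. The remaining nonopen orbits are those of the five flags
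\[
A;\qquad B;\qquad A\subset E_2\oplus E_3;\qquad E_3\subset B;\qquad A\subset B .
\]
For each of them, $S_x$ is the product of the diagonal torus of $S_0$ with a unipotent group.

Let $t=\diag(a,a^{-1})\in S_0$ with $|a|<1$. We denote the eigenspaces of $\operatorname{Ad}t$ for $a^{\pm2}$ by subscripts $\pm$. In all five cases one reads off:
\begin{enumerate}
\item[(i)] $\mathfrak c_-=0$ and $(\mathfrak s_x)_-=0$;
\item[(ii)] $(\mathfrak s_x)_+$ projects onto $(\mathfrak l_x)_+$;
\item[(iii)] each $W_j$ contains at least as many $e_i$ with $i$ odd as with $i$ even.
\end{enumerate}
Put $l=\dim(\mathfrak l_x)_+$ and $n_\pm=\dim(\mathfrak n_x)_\pm$, so that $l+n_++n_-=9$. By (i), the four dimensional space $\mathfrak s_+$ maps onto $\mathfrak g_+/(\mathfrak q_x)_+$. Hence $\dim(\mathfrak s_x)_+=4-n_-$.

Filter $\Sym^d\mathfrak c_\C$ by characters of $S_x$. By (i), they have absolute value at most $1$ at $t$. By (ii), a functional on a graded piece factors through the Jacquet module of $\sigma$ along $(\mathfrak l_x)_+$, and $t$ is central in the corresponding Levi subgroup. The eigenvalues of $t$ on this Jacquet module have absolute value at most $|a|^l$. This follows from Casselman's criterion, together with (iii) and $s_1\ge s_2\ge\cdots$. After including the modulus characters, the eigenvalues have absolute value at most
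\[
|a|^{\,l+(n_+-n_-)-2(4-n_-)}=|a|<1 .
\]
Since $\chi_S(t)=1$, the space \eqref{bruhat} vanishes.

For nonarchimedean $\K$, coinvariants under unipotent groups are exact. The same arguments therefore kill all homology of the nonopen orbits, which gives bijectivity.
\end{proof}

\begin{lem}\label{cont}
Let $\K$ be archimedean, and let $\sigma$ be an irreducible representation of $(\BD^\times)^3$. If $\Hom_{S_0}(\sigma,\chi_S)\ne0$, then the parabolic induction of $\sigma$ to $G_\BD$ has $m\ge1$.
\end{lem}
\begin{proof}
Fix a nonzero $T\in\Hom_{S_0}(\sigma,\chi_S)$, and induce from the lower block triangular subgroup $\bar P$. Let $p$ be the real regular function on $G_\BD$ whose value on $\bar PU$ is the square of the usual absolute value of $\det a_1/\det a_3$, where $a_1,a_2,a_3$ are the diagonal blocks of the $\bar P$-component. It is built from leading minors and is right $S$-invariant. For $\operatorname{Re}s\gg0$ the integral
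\[
j_s(f)=\int_UT(f(u))\,\xi(u)^{-1}du
\]
converges, by moderate growth. It is a nonzero element of $\Hom_S(\Ind(\sigma\otimes p^{-s}),\chi_S)$.

Write $\sigma$ as a quotient of a principal series; for nonsplit $\BD$ it is already finite dimensional. Then $j_s$ becomes a distribution on $G_\BD$ with finite dimensional values, and $j_s=p^{s-s_0}j_{s_0}$. It is equivariant under a minimal parabolic subgroup on the left and under $S$ on the right. These groups have finitely many orbits after complexification, so $j_{s_0}$ is holonomic. By Bernstein's theorem, as used in \cite{GSS}, $j_s$ continues to a meromorphic family of distributions.

In the compact picture, the kernel of the map from the principal series onto $\Ind(\sigma\otimes p^{-s})$ does not depend on $s$. It is therefore killed by the whole family. The leading Laurent coefficient at $s=0$ is the required functional.
\end{proof}

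\begin{proof}[Proof of Proposition \ref{deform}]
(a) A deformation twists $\sigma$ by a character which is trivial on $S\cap L$. So for nonarchimedean $\K$ the assertion follows from Lemma \ref{open}. For $\K=\R$ we have $S\cap L=S_0$, and $\dim\Hom_{S_0}(\sigma,\chi_S)\le1$ by \cite[\S11.1]{JSZ}. By Lemmas \ref{open} and \ref{cont}, this dimension equals $m(I_\BD(\phi))$. Over $\C$ there are no even parameters.

(b) Let $\K$ be archimedean. By irreducibility we may reorder the inducing data and group the characters in pairs. Then $I(\phi)$ is induced from three generic representations of $\GL_2(\K)$, one of which is a principal series. The leading Laurent coefficient of the Rankin-Selberg integral for the other two \cite{Ja} gives a nonzero continuous trilinear form. Now apply Lemma \ref{cont}.

Let $\K$ be nonarchimedean. Let $\mathcal O$ be the coordinate ring of the complex torus of deformations of the inducing data, and let $I_{\mathcal O}$ be the induced family. By \eqref{uniq} and \cite[Appendix B]{AGS}, the invariants of $\ind_S^G\chi_S^{-1}$ under any compact open subgroup are finitely generated over the Hecke algebra. Hence the $(S,\chi_S)$-coinvariants of $I_{\mathcal O}$ form a finitely generated $\mathcal O$-module. By Theorem \ref{wan}, its support contains all tempered points. These are Zariski dense, so every fibre is nonzero.
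\end{proof}

\section{The summand $R_-$}\label{minus}

In this section $\K$ is nonarchimedean, with uniformizer $\varpi$, and $R=R_-$. Our aim is the following.

\begin{prp}\label{disj}
One has $\Hom_S\bigl(\ind_H^G(R\otimes\chi\circ\lambda),\chi_S\bigr)=0$.
\end{prp}

Identify $H\bks G$ with the symplectic forms $J$ on $V$, up to scalars. The induced representation consists of the compactly supported sections of a sheaf whose stalk at $J$ is $R$, viewed as a representation of $\GSp(J)$. All elements of $S\cap\GSp(J)$ used below satisfy $\lambda=\det a$. So $\chi$ cancels throughout, and we write the proof for $\chi=1$. We use Bernstein's localization principle \cite{Be1} freely.

There are five $S$-stable strata:
\[
\begin{array}{ll}
X_1:&V_1\text{ and }V_2\text{ are nondegenerate};\\
X_2:&V_1\text{ is isotropic and }V_2\text{ is nondegenerate};\\
X_3:&V_1\text{ is nondegenerate and }V_2\text{ is degenerate};\\
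X_4:&V_1\text{ is isotropic, }V_2\text{ is degenerate, and }V_2\ne V_1^\perp;\\
X_5:&V_2=V_1^\perp .
\end{array}
\]
Both $X_5$ and $X_4\cup X_5$ are closed. Write $\la\,,\ra$ for the determinant form on $E$.

\begin{lem}\label{tri}
Let $J=\la\,,\ra\otimes T$ on $V=E\otimes\K^3$, with $T$ symmetric and nondegenerate. Then $S_0\subset\GSp(J)$ has no nonzero invariant functional on $R$.
\end{lem}
\begin{proof}
Diagonalize $T$. A nonzero invariant functional gives one on $\CS(D)^{\otimes3}$ for the group
\[
\Gamma=\{(a,\gamma)\in\GL_2(\K)\times\mathrm{GSO}(D):\det a=\lambda(\gamma)\}.
\]
By \cite{JL}, each factor $\CS(D)$ is a direct summand of a sum of restrictions to $\Gamma$ of representations $\mathrm{JL}(\tau)\boxtimes\tau^\vee\boxtimes\tau$. Here $\tau$ is an irreducible representation of $D^\times$. So a tensor product of three such representations has a nonzero $\Gamma$-invariant functional.

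The group $\Gamma$ is normal in $\GL_2(\K)\times\mathrm{GSO}(D)$ with abelian quotient, and it has finite index modulo the centre. Hence we may choose the functional to transform by a character $\mu(\det a/\lambda(\gamma))$. After twisting $\tau_1$, it becomes invariant. Then $\tau_1\otimes\tau_2\otimes\tau_3$ and its Jacquet-Langlands transfer both carry invariant trilinear forms. This contradicts Prasad's dichotomy \cite[Theorem 1.2]{Pr}.
\end{proof}

\begin{lem}\label{x123}
None of $X_1,X_2,X_3$ carries a nonzero $(S,\chi_S)$-equivariant functional.
\end{lem}
\begin{proof}
Each orbit in $X_1$ contains a form $\la\,,\ra\otimes T$ with $T$ diagonal, and its stabilizer is $S_0$. So Lemma \ref{tri} applies.

The $U$-orbits in $X_2$ are parametrized by $\beta\in\GL_2(\K)$. The representative $J_\beta$ is the orthogonal sum of $\la\,,\ra$ on $E_3$ and the pairing $\la\beta x,y\ra$ between the isotropic planes $E_1$ and $E_2$. The group $S_0$ acts on $\beta$ by conjugation.

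Use $\diag(\beta,1,1)$ to identify $J_\beta$ with $J_1$, a form of the type in Lemma \ref{tri}. The $(U,\xi)$-coinvariants over $\beta$ are then the coinvariants of $R$ under $\mathfrak{sl}_2\subset\Hom(E_2,E_1)$, for the character $Y\mapsto\psi(\tr\beta^{-1}Y)$. On the set of $\beta$ with a given characteristic polynomial, the map from $\beta$ to this character is a closed embedding into $\mathfrak{sl}_2^*$. Hence the $(U,\xi)$-coinvariants over this set form a quotient of $R$ as an $S_0$-module. Lemma \ref{tri} and localization finish the case of $X_2$.

The stratum $X_3$ is treated in the same way, with $E_2,E_3$ in place of $E_1,E_2$.
\end{proof}

Let $\CM$ be the space of $(U,\xi)$-coinvariants of the sections over $X_4\cup X_5$. Let $\CM_4\subset\CM$ be the part coming from $X_4$. Both are representations of $S_0/Z$.

\begin{lem}\label{x45}
We have $\CM/\CM_4\cong\St$. Moreover $\dim\Hom_{S_0}(\CM_4,\C)\le1$, and only one $S$-orbit $\mathcal O\subset X_4$ can carry such a functional. This orbit is closed in $X_4$.
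\end{lem}
\begin{proof}
A $U$-orbit in $X_5$ is represented by the orthogonal sum of $\la\,,\ra$ on $E_2$ and a pairing $\la\beta x,y\ra$ between $E_1$ and $E_3$. Its stabilizer in $U$ is the unipotent radical of the stabilizer of $V_1$ in $\GSp(J)$. On it, $\xi$ equals $\psi(\tr(1-\beta)b)$, where $b$ is the $(1,2)$ block. By (R2), only $\beta=1$ contributes, and it contributes $\St$.

Let $J\in X_4$. The spaces $V_1\cap V_2^\perp$, $V_2^\perp$ and $V_1^\perp$ determine lines $\ell_1,\ell_2,\ell_3$ in $V_1$, $V_2/V_1$ and $V/V_2$, hence in $E$. Let $e$ span $\ell_1$. For $y\in V_1+V_2^\perp$, the map
\[
v\mapsto J(v,e)y+J(v,y)e
\]
lies in $\mathfrak u$, and also in the nilradical of the stabilizer of $\ell_1$ in $\mathfrak{sp}(J)$. The choice $y=e$ gives the long root group, on which $\xi$ is trivial. The choices $y\in V_1$ and $y\in V_2^\perp$ give rank one maps $E_2\to E_1$ and $E_3\to E_2$. Their (image, kernel) pairs are $(\ell_1,\ell_2)$ and $(\ell_2,\ell_3)$. By (R1), the form $J$ contributes only if these maps have trace zero, that is, only if $\ell_1=\ell_2=\ell_3$.

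In that case $J$ is $S$-conjugate, up to a scalar, to a form whose only nonzero entries above the diagonal are
\[
J(e_1,e_6)=J(e_2,e_4)=1,\qquad J(e_3,e_5)=c .
\]
The Lie algebra of its stabilizer in $S$ contains $E_{24}$, $E_{35}$ and
\[
(E_{12}-E_{46})+(E_{56}-cE_{13})+(E_{34}+cE_{25}).
\]
The linear form defining $\chi_S$ takes the values $1$, $1$ and $-1-c$ on these elements. On $e_1^\perp/e_1$ they span the nilradical of a Siegel parabolic, and the resulting character corresponds to the binary form $(X-Y)(X-Y/c)$.

By (R1), this binary form must be the Gram form of two elements of $D$. For $c\ne1$ it is nondegenerate and isotropic, so this is impossible. For $c=1$ such pairs form one $\oO(D)$-orbit, so the coinvariants have dimension one. The conditions $\ell_1=\ell_2=\ell_3$ and $c=1$ define a single orbit, which is closed in $X_4$.
\end{proof}

Let $N_0=S_0\cap N$, and let $K_0\subset S_0$ be the integral points. Put $\delta(zn\diag(\alpha,1)k)=|\alpha|$ for $z\in Z$, $n\in N_0$ and $k\in K_0$. The functions on $S_0$ which transform on the left like $\delta$ are the densities on $\mathbb P^1(\K)$. Those of total mass zero form $\St$.

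\begin{lem}\label{germ}
There is an equivariant map $F\mapsto\CW_F$ from $\CM$ to $C^\infty(ZN_0\bks S_0)$ with the following properties.
\begin{enumerate}
\item[(a)] For $F\in\CM_4$ the function $\CW_F$ has compact support, and $F\mapsto\int\CW_F$ spans $\Hom_{S_0}(\CM_4,\C)$.
\item[(b)] For every $F$, the function $\CW_F$ vanishes where $\delta$ is small. Where $\delta$ is large, it equals the image of $F$ under an isomorphism $\CM/\CM_4\cong\St$.
\end{enumerate}
\end{lem}
\begin{proof}
For $r\in\K^\times$ put $g_r=x_{32}(r)$, so that $Hg_r\in X_4$. The stabilizer of this point in $S$ is $ZN_0U_r$, where $U_r\subset U$ has Lie algebra spanned by
\[
E_{16},\quad E_{15}-E_{26}+rE_{36},\quad E_{14}+E_{36},\quad E_{25}-rE_{35},\quad E_{24}-E_{35}.
\]
Conjugation by $g_r$ turns these into
\[
E_{16},\quad E_{15}-E_{26},\quad E_{14}+E_{36},\quad E_{25},\quad E_{24}-E_{35}+rE_{34}.
\]
Choose $y_r\in D$ such that $x_{25}(z)$ acts by $\psi(-rz)$ at the point $(0,y_r,0)$. The norm of $y_r$ is a fixed multiple of $r$. Then $l_r(\varphi)=\varphi(0,y_r,0)$ is a $\chi_S$-equivariant functional for the stabilizer. Hence $Hg_r\in\mathcal O$. Define
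\[
\CW_F(h)=\int_{U_1\bks U}l_1(F(g_1uh))\,\xi(u)^{-1}du,\qquad h\in S_0 .
\]
The integrand has compact support, because unipotent orbits in an affine variety are closed. Part (a) follows from Lemma \ref{x45}.

The elements $u=x_{13}(a)x_{23}(b)u'$, with
\[
u'\in1+\la E_{26},E_{35},E_{36},E_{45},E_{46}\ra,
\]
give coordinates on $U_r\bks U$ outside the null set $1+rb=0$. The invariant measure is $|1+rb|\,da\,db\,du'$. Moving $\diag(r^{-1},1)$ to the left produces a factor $|r|^{-1}$ from $R$ and a Jacobian $|r|$. Thus
\[
\CW_F(\diag(r^{-1},1))=\int_{U_r\bks U}l_r(F(g_ru))\,\xi(u)^{-1}du .
\]
The continuous function $J(e_2,e_4)^3/\mathrm{Pf}(J)$ equals $\pm r^3$ on $Hg_rU$. So the integral vanishes for large $r$.

By (a), the germ of $\CW_F$ at $\delta=\infty$ depends only on the image of $F$ in the irreducible module $\CM/\CM_4$. It is therefore enough to compute one nonzero germ. Take $\varphi\in R$ with $\varphi(0)\neq0$, and a sufficiently small principal congruence subgroup $K(\varpi^n)$ of $G$. Let $F$ be supported on $HK(\varpi^n)$, with $F(hk)=R(h)\varphi$.

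Put $a'=a/(1+rb)$ and $b'=b/(1+rb)$. Then $g_ru=h\,\kappa\,u''$, where
\[
h=x_{13}(a')x_{23}(b')x_{46}(-a')x_{45}(b')\in H,\qquad u''=x_{46}(a')x_{45}(-b')u',
\]
\[
\kappa=\diag\left(\begin{bmatrix}1&-ra'&0\\0&(1+rb)^{-1}&0\\0&r&1+rb\end{bmatrix},\,I_3\right).
\]
Also $\xi(u)=\psi(ra'b)\,\xi(u'')$.

Let $|r|\le|\varpi|^n$, and suppose that $\kappa u''\in HK(\varpi^n)$. Inspect the entries
\[
(1,6),\ (3,4),\ (3,5),\ (3,6),\ (4,5),\ (2,6),\ (4,6),\ (5,6)
\]
of the form $J_0(\kappa u''\cdot,\kappa u''\cdot)$, in this order. They show that $rb$, $ra'$ and the entries of $u''-1$ are all divisible by $\varpi^n$. The converse is clear. Up to a positive constant, our integral is therefore
\[
\iint_{|ra'|,\,|rb|\le|\varpi|^n}\psi(-ra'b)\,\varphi(0,y_r,b'y_r)\,da'\,db .
\]
Integration over $a'$ gives a factor $|\varpi|^n|r|^{-1}$, and confines $b$ to a compact group independent of $r$. Since $y_r\to0$ as $r\to0$, the result for small $r$ is $c\,|r|^{-1}\varphi(0)$ with $c>0$.

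The same computation applies to the $K_0$-translates of $F$. So the germ of $\CW_F$ is $h\mapsto c\,(R(h)\varphi)(0)$, a nonzero element of $\St$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{disj}]
By Lemma \ref{x123}, it suffices to show that an $S_0$-invariant functional $\Lambda$ on $\CM$ is zero. On $\CM_4$ we have $\Lambda(F)=c\int\CW_F$ for some constant $c$.

Choose an Iwahori fixed $F\in\CM$ with nonzero image $f\in\St$. The density $f$ has masses $\mu$ and $-\mu$ on the two Iwahori orbits in $\mathbb P^1(\K)$, with $\mu\neq0$. Put $w=\left[\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right]$ and $K_1=wK_0w^{-1}$. The averages of $F$ over $K_0$ and over $K_1$ lie in $\CM_4$, since $\St$ has no vectors fixed by these groups. Evaluating $\Lambda$ on the two averages gives, for large $T$,
\[
c\int_{\delta(h)\le T}\CW_F(h)\,dh=\Lambda(F)=c\int_{\delta(hw)\le T}\CW_F(h)\,dh .
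\]
The ratio $\delta(hw)/\delta(h)$ is $|\varpi|$ on one Iwahori orbit and $|\varpi|^{-1}$ on the other. By Lemma \ref{germ}(b), the two integrals differ by $\pm2\mu$ times the volume of the units. Hence $c=0$. So $\Lambda$ factors through $\St$, and it is zero.
\end{proof}

\section{The summand $R_+$}\label{plus}

Let $\pi$ be a generic representation of $G$ with central character $\chi^2$. Let $W$ be a Whittaker function of $\pi$ for
\[
\psi_N(n)=\psi(n_{12}+n_{23}+n_{34}-n_{45}-n_{56}),
\]
and let $f_s$ be a flat section of $\CI(s)$. After a change of variables, the local integral of \cite{GR} is
\[
\Psi(s,W,f)=\int_{Z(N\cap P_H)\bks H}W(h)\,f_s(h)\,\chi(\lambda(h))^{-1}dh .
\]

\begin{prp}\label{support}
Let $\K$ be nonarchimedean and let $\pi$ be tempered. If $m(\pi)=1$, then $\Psi(0,\cdot,\cdot)$ is nonzero on $R_+$ and zero on $R_-$. If $m(\pi)=0$, it is zero on $R_+$ and nonzero on $R_-$.
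\end{prp}

The first lemma holds over any local field. We abbreviate $\chi^{-1}\circ\lambda$ to $\chi^{-1}$.

\begin{lem}\label{zeta}
Let $\pi$ be tempered.
\begin{enumerate}
\item[(a)] The integral $\Psi$ converges absolutely near $s=0$. The convergence is uniform for small deformations of $\pi$.
\item[(b)] The formula $\CU F(g)=\int_{(N\cap P_H)\bks N}F(ng)\psi_N(n)\,dn$ defines a unitary isomorphism
\[
\Ind_H^G(\CI(0)\otimes\chi^{-1})=\Ind_{P_H}^G\chi^{-1}\ \longrightarrow\ \Ind_{ZN}^G(\chi^{-2}\psi_N^{-1}).
\]
\item[(c)] The form $\Psi(0,\cdot,\cdot)$ is not identically zero.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The group $N\cap H$ is the product of $N\cap P_H$ and the root group $x_{34}$. The integral of $|f_s|$ over this root group converges for $\operatorname{Re}s>-1$. Use the Iwasawa decomposition of $H$ and the standard bound for Whittaker functions. In terms of the simple roots $\alpha_1,\alpha_2,\alpha_3$ of $H$, with $\alpha_3$ long, the integrand on the torus is bounded by
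\[
|\alpha_1\alpha_2^2|^{1+\operatorname{Re}s}\,|\alpha_3|^{(1+\operatorname{Re}s)/2}\,|\alpha_1\alpha_2\alpha_3|^{-\epsilon}
\]
times a Schwartz function of the $\alpha_i$. Here $\epsilon$ is small when the deformation is small. This proves (a).

(b) We unfold four times as in \S\ref{mackey}. Each time, $A$ is the unipotent radical of the parabolic subgroup with the listed ordered blocks, and $\eta^{-1}$ is $\psi$ of the listed linear form.
\[
\begin{array}{l|l}
\{1,2,4\},\{3,5,6\}&n_{23}-n_{45}\\
\{1\},\{2,4\},\{3,5\},\{6\}&n_{12}+n_{23}-n_{45}-n_{56}\\
\{1\},\{2\},\{3,4\},\{5\},\{6\}&n_{12}+n_{23}-n_{45}-n_{56}\\
\{1\},\{2\},\{3\},\{4\},\{5\},\{6\}&n_{12}+n_{23}+n_{34}-n_{45}-n_{56}
\end{array}
\]
In the first step $\widehat A$ is the space of skew forms on $\CL$, and the nonzero forms make up one orbit. In the second step it is a plane, and the nonzero vectors make up one orbit. The stabilizer is then generated by $A$, the torus $\diag(a,a,a,d,d,d)$ and the root group of $E_{24}-E_{35}$. In the third step $\widehat A$ is a line, on which $x_{43}$ acts simply transitively. In the fourth step it is a line on which the torus has an open orbit, with stabilizer $Z$. The composite map is $\CU$, whose integral converges absolutely on smooth compactly supported sections.

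(c) Inverse Fourier transforms, and extension by zero from open orbits, preserve Schwartz sections. So every smooth compactly supported element of the target of $\CU$ equals $\CU F$ for a Schwartz section $F$. By Fubini's theorem,
\begin{equation}\label{pair}
\int_{ZN\bks G}\CU F(g)\,W(g)\,dg=\int_{H\bks G}\Psi(0,\pi(g)W,F(g))\,dg .
\end{equation}
The left side can be made nonzero.
\end{proof}

From now on $\K$ is nonarchimedean. Realize the Weil representation $\omega$ of $\Sp_6\times\oO(2,2)$ on $\CS(\Hom(\K^2,V))$. Pairs $(h,a)\in H\times\GL_2(\K)$ with $\lambda(h)=\det a$ act unitarily by $\Phi(x)\mapsto\Phi(h^{-1}xa)$. This includes one factor $\SL_2'$ of $\oO(2,2)$. The other factor $\SL_2''$ commutes with all these operators, and $\SL_2'\cdot\SL_2''$ has finite index in $\oO(2,2)$.

The map onto $R_+$ is
\[
f_\Phi(h)=\int_{\Hom(\K^2,\CL)}\Phi(h^{-1}xa)\,dx,\qquad\det a=\lambda(h).
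\]
Let $\CH$ be the unitary representation of $H/Z$ on $L^2(\Hom(\K^2,V)/\SL_2')$. Let $[\Phi]\in\CH$ be the integral of $\Phi$ over $\SL_2'$.

\begin{lem}\label{unf}
The representation $\Ind_H^G(\CH\otimes\chi^{-1})$ is a multiple of $\Ind_S^G\chi_S^{-1}$.
\end{lem}
\begin{proof}
Decompose $\CH$ according to the value of $J_0$ on the two columns of $x$. This shows that $\CH$ is a multiple of $L^2(H_1\bks H)$, where $H_1$ is the stabilizer of a nondegenerate plane. After conjugation in $G$,
\[
H_1=\{(h,a)\in\GSp(V_2)\times\GL(E_3):\lambda(h)=\det a\}.
\]
Unfold along $\Hom(E_3,V_2)$. A generic character is a surjection $V_2\to E_3$ with nondegenerate kernel. After conjugation by $\GL(V_2)$, every generic orbit gives the restriction of $\xi^{-1}$, with stabilizer
\[
\{\diag(a_1,a,a):\det a_1=\det a\}.
\]
Now unfold along $U$. The generic characters are given by invertible matrices. After conjugation by $\GL(E_1)$, every generic orbit gives $\xi^{-1}$, with stabilizer $S_0$.
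\end{proof}

Let $\Xi$ be the Harish-Chandra function of $G$.

\begin{lem}\label{doubling}
For all $\Phi,\Phi'$, with $\det a=\lambda(h)$, we have
\[
\int_{Z\bks H}\int_{\oO(2,2)}\Xi(h)\,|\la\omega(g)\omega(h,a)\Phi,\Phi'\ra|\,dg\,dh<\infty .
\]
Moreover, there are finitely many $\Phi_i'$, depending only on $\Phi'$, such that
\begin{equation}\label{coef}
\la hf_\Phi,f_{\Phi'}\ra_{\CI(0)}=\sum_i\int_{\SL_2''}\la h[\omega(b)\Phi],[\Phi_i']\ra_\CH\,db .
\end{equation}
\end{lem}
\begin{proof}
Use the Cartan decompositions of the two similitude groups. Let $e^{\pm x_i}$ and $e^{\pm y_j}$ be the absolute values of the eigenvalues, divided by $|\lambda|^{1/2}$. Order them so that $x_1\ge x_2\ge x_3\ge0$ and $y_1\ge y_2\ge0$. Up to polynomial factors, we have the following bounds:
\begin{itemize}
\item the Haar measures contribute $\exp(6x_1+4x_2+2x_3+2y_1)$;
\item $\Xi$ contributes $\exp(-5x_1-3x_2-x_3)$;
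\item the matrix coefficient of $\omega$ contributes $\exp(-\sum_{i,j}\max(x_i,y_j))$.
\end{itemize}
The product is at most $\exp(-\max(x_1,y_1))$, which proves convergence.

The form $\int_{\oO(2,2)}\la\omega(g)\Phi,\Phi'\ra\,dg$ is $\Sp_6$-invariant and factors through the irreducible module $R_+$. It is nonzero, as one sees from nonnegative functions in the Schr\"odinger model. So it is a nonzero multiple of $\la f_\Phi,f_{\Phi'}\ra$. Splitting $\oO(2,2)$ into cosets of $\SL_2'\cdot\SL_2''$ gives \eqref{coef}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{support}]
By Lemma \ref{zeta}(c), we only need the two vanishing statements.

Suppose that $\Psi(0,\cdot,\cdot)$ is nonzero on $R_-$. The right side of \eqref{pair} then gives a surjection $\ind_H^G(R_-\otimes\chi^{-1})\to\pi^\vee$. Proposition \ref{disj}, applied to $\chi^{-1}$ and $\psi^{-1}$, and \eqref{dual} give $m(\pi)=0$.

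Now suppose that $m(\pi)=0$. By Theorem \ref{wan}, the parameter of $\pi$ is even. Let $\mathcal C$ be the connected component of $\pi^\vee$ in the tempered dual with central character $\chi^{-2}$. By Proposition \ref{deform}(a) and \eqref{dual}, no member of $\mathcal C$ has an $(S,\chi_S^{-1})$-equivariant functional. Almost every representation in the decomposition of $\Ind_S^G\chi_S^{-1}$ has one \cite{Be2}. So by Lemma \ref{unf}, the set $\mathcal C$ has spectral measure zero in $\Ind_H^G(\CH\otimes\chi^{-1})$.

Let $\rho$ be $\CH$ or $R_+$. The matrix coefficients of $\Ind_H^G(\rho\otimes\chi^{-1})$ are obtained from the distributions
\[
B_\rho(\alpha)=\int_{Z\bks H}\alpha(h)\,\chi(\lambda(h))^{-1}\la\rho(h)v,v'\ra\,dh
\]
by convolving with test functions on both sides. Here $v,v'$ are images of Schwartz functions $\Phi,\Phi'$. By Lemma \ref{doubling}, these distributions extend continuously to the Harish-Chandra Schwartz algebra. Thus both induced representations are tempered. By the Plancherel theorem \cite{Wa}, $\mathcal C$ has spectral measure zero if and only if all $B_\rho$ vanish on the direct factor of the Schwartz algebra attached to $\mathcal C$. This holds for $\CH$. By \eqref{coef} and Fubini's theorem, it holds for $R_+$.

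Therefore, for $F\in\ind_H^G(R_+\otimes\chi^{-1})$, the function $\CU F$ has no spectrum in $\mathcal C$. It pairs to zero with all wave packets of Whittaker functions of the tempered deformations of $\pi$ \cite{Del}. By Lemma \ref{zeta}(a), the integral \eqref{pair} is absolutely convergent and continuous in the deformation parameter. So it vanishes identically. Taking $F$ with small support modulo $H$ gives $\Psi(0,W,f)=0$ for all $f\in R_+$.
\end{proof}

\section{Cusp forms and gamma factors}\label{glob}

The following lemma is a variant of the Burger-Sarnak argument; compare \cite[Appendix A]{ILM}. Let $k$ be a totally complex number field and $\omega$ a Hecke character of finite order. Let $\Sigma_f$ be a finite set of finite places, outside which $\omega$ and the global additive character are unramified.

\begin{lem}\label{global}
For $u\in\Sigma_f$, let $\pi_u$ be a tempered representation of $\GL_6(k_u)$ with central character $\omega_u$. Assume that one of them, $\pi_w$, is supercuspidal. Then there are cuspidal representations $\Pi$ of $\GL_6(\BA)$ with central character $\omega$ such that:
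\begin{enumerate}
\item[(a)] $\Pi$ is unramified at the finite places outside $\Sigma_f$, and tempered at infinity;
\item[(b)] for $u\in\Sigma_f$, the component $\Pi_u$ is an arbitrarily small deformation of $\pi_u$.
\end{enumerate}
\end{lem}
\begin{proof}
A nontempered unitary generic representation of $\GL_6(\C)$ is induced from characters, two of which agree on the unit circle. Its infinitesimal character $(\nu,\nu')$ is therefore a zero of
\[
\prod_{i\ne j,\ i'\ne j'}\bigl((\nu_i-\nu_j)-(\nu'_{i'}-\nu'_{j'})\bigr).
\]
Let $z$ be the product, over the infinite places, of the corresponding central elements of the enveloping algebras. It is nonzero on some generic representation with central character $\omega_\infty$. So it is a nonzero invariant differential operator on $\ind_{ZN}^G(\omega_\infty\psi_N)$.

Choose $\Phi=\bigotimes\Phi_u$ in the compact induction of $\omega\psi_N$ from $ZN(\BA)$, as follows. At the finite places outside $\Sigma_f$, take the standard unramified function. Let $\Phi_w$ be a Whittaker function of $\pi_w$. Let $\Phi_\infty=z\Phi^0_\infty\ne0$, with $\Phi_\infty^0$ supported near $ZN(k_\infty)$. The remaining factors are arbitrary. The series
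\[
\theta(g)=\sum_{\gamma\in ZN(k)\bks G(k)}\Phi(\gamma g)
\]
is cuspidal. It lies in the closed span of the representations $\Pi$ satisfying (a).

Let $g$ range over a compact subset of $\prod_{u\in\Sigma_f}G(k_u)$, and unfold $\la g\theta,\theta\ra$. Only finitely many $\gamma$ contribute, since $N(k)\bks N(\BA)$ is compact and $ZN\bks G$ is quasi-affine. After shrinking the support of $\Phi_\infty^0$, only $\gamma=1$ contributes. Thus $\la g\theta,\theta\ra$ is a positive multiple of the matrix coefficient of $\bigotimes_{u\in\Sigma_f}\Phi_u$. Every tempered representation lies in the support of the Whittaker Plancherel measure \cite{Del}. Hence $\bigotimes\pi_u$ is a limit, in the Fell topology, of local components of such $\Pi$.

In particular, the cuspidal support of $\Pi_u$ tends to that of $\pi_u$. The exponents of $\Pi_u$ are at most $\frac12-\frac1{37}$ in absolute value \cite{MS}. The real exponents in the cuspidal support of a tempered representation lie in $\frac12\mathbb Z$, so the exponents of $\Pi_u$ tend to $0$. A tempered representation of $\GL_6$ is determined by its cuspidal support, and (b) follows.
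\end{proof}

Let $\gamma^{\rm Sh}$ denote the Langlands-Shahidi factors \cite{Sh}. They are multiplicative and satisfy the global functional equation. They agree with the Artin factors at archimedean places and for principal series. The next proof combines a global comparison with stability, a pattern that goes back to Deligne \cite{De}; see also \cite{CST}.

\begin{prp}\label{gamma}
Let $\K$ be nonarchimedean, let $\pi=I(\phi)$ be generic, and let $\mu$ be a character of $\K^\times$. Then
\[
\gamma^{\rm Sh}(s,\pi,\Lambda^3\otimes\mu,\psi)=\gamma(s,\Lambda^3\phi\otimes\mu,\psi).
\]
\end{prp}
\begin{proof}
Both sides are rational in the unramified twists of the inducing data. So we may assume that $\pi$ is tempered and $\mu$ has finite order, and we may replace $\pi$ by a sequence of such twists tending to it.

Choose a CM field $k$, with maximal real subfield $k^+\neq\mathbb Q$, and a place $v$ of $k$ split over $k^+$ with $k_v=\K$. Consider a totally definite unitary group in six variables. Apply the argument of Lemma \ref{global}, with $N$ replaced by the trivial group and with the support shrunk at an auxiliary split finite place. It gives automorphic representations of any prescribed weight, supercuspidal at a further split place, whose components at $v$ tend to $\pi$. Their base changes $\Pi$ to $\GL_6(\BA_k)$ are cuspidal, regular algebraic and conjugate self-dual \cite{La}.

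Each $\Pi$ has a pure, totally odd, polarized compatible system $\mathcal R$ of Galois representations, compatible with the local Langlands correspondence at all places \cite[Theorem 2.1.1]{BLGGT}. Choose the weight so that $\Lambda^3\mathcal R$ is regular, that is, has distinct Hodge-Tate numbers.

By the Grunwald-Wang theorem there is a Hecke character $\boldsymbol\mu$ of finite order with $\boldsymbol\mu_v=\mu$, and with $\boldsymbol\mu_u=\eta_u^3$ for a highly ramified $\eta_u$ at every other finite place where $\Pi$ ramifies. The system $\Lambda^3\mathcal R\otimes\boldsymbol\mu$ is again regular, pure and totally odd polarized. By \cite[Corollary 2.2]{PT}, the L-function of such a system is meromorphic and satisfies the functional equation with the Artin local factors. Comparing with Shahidi's functional equation, we see that the product over all places of the ratios $\gamma^{\rm Sh}/\gamma$ is $1$.

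The ratio is $1$ at infinity and wherever $\Pi$ is unramified. Let $u\neq v$ be a ramified place. By \cite[Theorem 1.1]{DS}, for sufficiently ramified $\eta_u$, the factor $\gamma^{\rm Sh}(s,\Pi_u\otimes\eta_u,\Lambda^3,\psi_u)$ is unchanged when $\Pi_u$ is replaced by a given generic representation with the same central character. The same is true of the Artin factor \cite{De}. Replacing $\Pi_u$ by a principal series shows that the ratio at $u$ is $1$. Hence so is the ratio at $v$.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{pfB}

After an unramified twist, $\chi$ has finite order. Choose a totally complex number field $k$, a place $v$ with $k_v=\K$, and a Hecke character $\boldsymbol\chi$ of finite order with $\boldsymbol\chi_v=\chi$. Choose $\Sigma_f$ containing $v$, another finite place $w$, and all finite places where $\boldsymbol\chi$ or the additive character ramifies. For $u\in\Sigma_f$ choose a tempered $\pi_u$ with central character $\boldsymbol\chi_u^2$, taking $\pi_v=\pi$ and $\pi_w$ supercuspidal. Let $\Sigma$ be the union of $\Sigma_f$ and the infinite places, and let $\Pi$ be given by Lemma \ref{global}.

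Let $E(f_s)$ be the Eisenstein series on $H(\BA)$ attached to a section of $\CI(s)$. Ginzburg and Rallis \cite{GR} proved that, for factorizable data unramified outside $\Sigma$,
\[
\int_{Z(\BA)H(k)\bks H(\BA)}\varphi(h)E(f_s)(h)\,\boldsymbol\chi(\lambda(h))^{-1}dh
=\frac{L^\Sigma(\frac{1+s}2,\Pi,\Lambda^3\otimes\boldsymbol\chi^{-1})}{\zeta^\Sigma(s+2)\,\zeta^\Sigma(2s+2)}\prod_{u\in\Sigma}\Psi(s,W_u,f_u).
\]
Here $\varphi\in\Pi$ has Whittaker function $\prod W_u$. See \cite{Zh} for this normalization of $s$.

Let $M_u(s):\CI(s)\to\CI(-s)$ be the standard intertwining operator, multiplied by a meromorphic scalar so as to be holomorphic and invertible at $s=0$. This is possible because it is unitary up to a scalar on the imaginary axis. We normalize it so that $M_u(0)$ is the identity at complex places, and the identity on $R_+$ at finite places. It then acts on $R_-$ by a scalar $c_u$, which depends only on $k_u$.

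Apply the functional equation of $E(f_s)$ and that of the self-dual function $L^\Sigma$. We obtain
\begin{equation}\label{compare}
\prod_{u\in\Sigma}\gamma^{\rm Sh}\bigl(\tfrac{1+s}2,\Pi_u,\Lambda^3\otimes\boldsymbol\chi_u^{-1},\psi_u\bigr)
=C(s)\prod_{u\in\Sigma}\frac{\Psi(-s,W_u,M_u(s)f_u)}{\Psi(s,W_u,f_u)},
\end{equation}
where the meromorphic function $C(s)$ does not depend on $\Pi$.

We choose the data so that $\Psi(0,W_u,f_u)\ne0$ for all $u\in\Sigma$. At infinity this is possible by Lemma \ref{zeta}(c). For $u\in\Sigma_f$, Proposition \ref{support} and continuity allow us to take $f_u\in R_+$ if $m(\pi_u)=1$, and $f_u\in R_-$ if $m(\pi_u)=0$. We only need $\Pi_u$ to be close enough to $\pi_u$.

Now let $s\to0$ in \eqref{compare}. All the zeta integrals are holomorphic there. The local L-factors at $u\in\Sigma$ are finite at $\frac12$, so by Proposition \ref{gamma} each gamma factor tends to a root number. Let $\phi_u$ be the parameter of $\pi_u$. By Lemma \ref{sign},
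\[
\prod_{u\in\Sigma_f}\eps(\phi_u,\boldsymbol\chi_u)=C(0)\prod_{u\in\Sigma_f,\ m(\pi_u)=0}c_u .
\]

Repeat the argument with $\pi_v$ replaced by a tempered principal series, keeping the other $\pi_u$. A principal series has $m=1$ and $\eps=1$, by Theorem \ref{wan} and Lemma \ref{sign}. Dividing the two identities gives
\[
\eps(\phi,\chi)=1\ \text{ if }m(\pi)=1,\qquad\eps(\phi,\chi)=c_v\ \text{ if }m(\pi)=0 .
\]

It remains to find $c_v$. Take $\chi=1$, and let $\pi$ be the Steinberg representation of $\GL_6(\K)$. Its parameter is the six dimensional irreducible representation $[6]$ of $\SL_2(\C)$, and
\[
\Lambda^3[6]=[10]\oplus[6]\oplus[4].
\]
Each summand has root number $-1$. So the value $\eps=-1$ occurs, and therefore $c_v=-1$. \qed

\section{Proof of Theorem \ref{A}}\label{pfA}

Let $\phi$ be even. By Proposition \ref{deform}(a) and Lemma \ref{sign}, both sides of the formula in (b) are invariant under deformation. So we may assume that $\phi$ is tempered. The formula then follows from Theorem \ref{wan} if $\K=\R$, and from Theorems \ref{wan} and \ref{B} if $\K$ is nonarchimedean. The irreducible representation with parameter $\phi$ is a quotient of $I_\BD(\phi)$, so (a) follows as well.

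Let $\phi$ be odd. Then $\eps(\phi,\chi)=1$ by Lemma \ref{sign}. For nonsplit $\BD$ there is no irreducible representation with parameter $\phi$, and both sides of (b) are zero. For split $\BD$, part (a) is \eqref{uniq}, and part (b) follows from \eqref{uniq} and Proposition \ref{deform}(b). \qed

\section{Some consequences}\label{cons}

\subsection{The quaternion algebra in the global conjecture}
Let $\Pi$ be a cuspidal representation of $\GL_6(\BA)$ with central character $\boldsymbol\chi^2$ and local parameters $\phi_u$. Suppose that the Ginzburg-Rallis period is nonzero on the transfer of $\Pi$ to $\GL_3(\mathbf D)$. The local components of this transfer are the $I_{\mathbf D_u}(\phi_u)$ \cite{BR}, and each of them has $m\ne0$. Theorem \ref{A} gives
\[
\eps(\mathbf D_u)=\eps(\phi_u,\boldsymbol\chi_u)\qquad\text{for every place }u .
\]
Hence at most one quaternion algebra has a nonzero period. If the global root number is $-1$, all the periods vanish. We do not address the relation with the central value itself.

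\subsection{The model for $\GL_4\times\GL_2$}
Let $\K$ be nonarchimedean. Let $\sigma$ be a discrete series of $L=\GL_4(\K)\times\GL_2(\K)$, with parameters $\phi_1,\phi_2$ such that $\det\phi_1\det\phi_2=\chi^2$. The representation $\Lambda^3(\phi_1\oplus\phi_2)\otimes\chi^{-1}$ is the sum of $\Lambda^2\phi_1\otimes\phi_2\otimes\chi^{-1}$, of $\phi_1\otimes\det\phi_2\otimes\chi^{-1}$, and of the dual of the latter. By Lemma \ref{open} and Theorem \ref{A},
\[
\Hom_{S\cap L}(\sigma,\chi_S)\ne0\iff\eps(\tfrac12,\Lambda^2\phi_1\otimes\phi_2\otimes\chi^{-1},\psi)=\det\phi_1(-1).
\]
This is the nonarchimedean form of the model considered in \cite[\S11.3]{JSZ}.

\end{document}
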